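\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{rmk}{Remark}

\newcommand{\A}{{\mathcal A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\renewcommand{\H}{\mathbb{H}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}
\title{Eshelby inclusions for nonlinear media in $\R^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve Eshelby's uniformity problem for nonlinear media in the plane: for each admissible field at infinity there is, up to homothety, exactly one bounded connected inclusion carrying a given uniform field, and it is strictly convex. We obtain this by extending Sakai's classification of null quadrature domains to nonlinear Beltrami equations. The same theorem classifies the global solutions of the planar obstacle problem for every uniformly elliptic operator, with no sign condition.
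\end{abstract}

\section{Introduction}

Let the plane be filled with a conducting medium in which the current $J$ depends on the field $E=\nabla u$ through a law $J=\A(E)$. We assume that $\A:\R^2\to\R^2$ is Lipschitz and strongly monotone:
\be\label{law}
|\A(E)-\A(E')|\le C|E-E'|,\qquad (\A(E)-\A(E'))\cdot(E-E')\ge c|E-E'|^2,
\ee
with $c>0$. Fix two vectors $E_0,J_0$ with $J_0\neq\A(E_0)$. A nonempty open set $U$, whose complement has positive area, is an \emph{Eshelby inclusion} if there is a Lipschitz function $u:\R^2\to\R$ such that
\be\label{eshelby}
\nabla u=E_0\ \text{ in }U,\qquad \operatorname{div}\big(J_0\,1_U+\A(\nabla u)\,1_{\R^2\setminus U}\big)=0\ \text{ in }\R^2 .
\ee
Thus $U$ is occupied by a second material, inside which the field and the current are uniform. No regularity of $\partial U$ is assumed. The same equations describe anti-plane shear of an elastic body and planar magnetostatics.

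When $\A$ is linear, ellipses have this property. Eshelby \cite{E1} proved the corresponding fact for ellipsoids in linear elasticity, and conjectured \cite{E2} that no other shape shares it. In the plane the conjecture was proved by Sendeckyj \cite{Se} for elasticity and by Ru and Schiavone \cite{RS} for \eqref{eshelby}. Kang and Milton \cite{KM} and Liu \cite{Liu} proved forms of it in higher dimensions, and disconnected examples were found in \cite{KKM,Liu}. These proofs rest on conformal mapping or on the Newtonian potential of $U$, and so on the linearity of the surrounding medium. For a general nonlinear medium it was not known, to our knowledge, whether a bounded Eshelby inclusion exists, or whether its shape is determined by the fields.

Theorem \ref{thm:eshelby} below answers both questions. If $U$ is bounded and connected then $\nabla u$ has a limit $E_\infty$ at infinity, and
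\be\label{admissible}
(E_\infty-E_0)\cdot(\A(E_\infty)-J_0)<0 .
\ee
Conversely every $E_\infty$ satisfying \eqref{admissible} arises from exactly one shape, up to translation and dilation. This shape is strictly convex, centrally symmetric and of class $C^1$. The unbounded connected inclusions are half-planes, strips, and one analogue of the parabola for each direction. The law $\A$ need not be smooth, isotropic or variational. Power laws, which do not satisfy \eqref{law}, are treated in Section \ref{se:examples}. We also show there that the shapes are not ellipses in general, so that uniqueness is the form in which Eshelby's conjecture survives.

We deduce this from Theorem \ref{main}, which lists all solutions of linear growth of
\be\label{fb}
f_{\bar z}=H(f_z)\quad\text{a.e. in }\{f\ne0\},\qquad f:\C\to\C,
\ee
where $H:\C\to\C$ is any strict contraction with $H(0)\neq0$. For $H\equiv1$ the function $\bar z-f$ is the Schwarz function of $\{f\ne0\}$, and the list is the one in Sakai's theorem on null quadrature domains \cite{Sa}.

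\paragraph{The obstacle problem.}
When $H$ is real-valued, \eqref{fb} is the equation satisfied by the complex gradient of a solution of the fully nonlinear obstacle problem $F(D^2u)=1_{\{u\ne0\}}$. For the Laplacian the classification of global solutions in all dimensions was completed by Eberle, Figalli and Weiss \cite{EFW}. Eberle and Yu \cite{EY} began the nonlinear classification. They treat nonnegative solutions with compact contact set, for convex $C^1$ operators in dimension at least three. Further results on global solutions are in \cite{CL,GS}, and \cite{CL} records the classification as open. Without the sign condition, Figalli and Shahgholian \cite{FS} classify the global solutions with uniformly thick contact set for convex $F$, and point to the general classification as the missing step in the regularity theory. Theorem \ref{thm:obstacle} gives the full classification in the plane, assuming only uniform ellipticity. Our methods are two-dimensional and we make no claim in higher dimensions.

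\paragraph{Methods.}
The main tool is a nonlinear difference quotient, the \emph{chord map}, which turns out to be quasiregular and takes the place of the Schwarz function. It encodes the injectivity of the maps $f-Az$, as $A$ ranges over the linear solutions. The use of quasiregularity for elliptic sets of matrices goes back to \v{S}ver\'ak \cite{Sv}, and the injectivity of such a family was used by Faraco and Sz\'ekelyhidi \cite{FSz} to confine the range of a gradient. For existence, and for uniqueness in the unbounded case, we use the classical hodograph transformation \cite{Bers}. In the existence proof we write it in an isothermal coordinate, as Kenyon and Prause \cite{KP} do for variational equations.

\section{The chord map}

We identify $\R^2$ with $\C$ and write $a\times b=\Im(\bar ab)$. Throughout, $H:\C\to\C$ is $k$-Lipschitz with $k<1$ and $H(0)\ne0$. Put $K=(1+k)/(1-k)$.

A \emph{global solution} is a map $f\in W^{1,2}_{\rm loc}(\C)$ which satisfies \eqref{fb} and $|f(z)|\le C(1+|z|)$. We write $\Lambda=\{f=0\}$ and $\Omega=\C\setminus\Lambda$. If $f$ is a global solution then so are $-f(-z)$ and the \emph{homothetic} maps $tf((z-c)/t)$, where $t>0$ and $c\in\C$.

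\paragraph{Quasiregular maps.}
A real-linear map $B$ is $K'$-quasiconformal if $\|B\|^2\le K'\det B$. A map in $W^{1,2}_{\rm loc}$ is \emph{quasiregular} if its differential is $K'$-quasiconformal a.e.\ for some constant $K'$; constant maps are allowed. We use the following facts from \cite[Chapters 3 and 5]{AIM}. A bounded family of $K'$-quasiregular maps is normal, and its limits are $K'$-quasiregular. A quasiregular map on an open subset of $\C$ has a Sto\"ilow factorization $\Phi\circ\chi$, where $\Phi$ is holomorphic and $\chi$ is a quasiconformal homeomorphism of $\C$; both $\chi$ and $\chi^{-1}$ have polynomial growth.

It follows that the open mapping theorem, the argument principle, Liouville's theorem and the removability of isolated singularities of bounded maps all hold for quasiregular maps. So does the following consequence of Rad\'o's theorem.
\begin{enumerate}
\item[(R)] Let $h$ be quasiregular in a domain $G$, and let $B$ be a disk which meets both $G$ and the interior of $\C\setminus G$. If $h$ tends to the same constant at each point of $B\cap\partial G$, then $h$ is constant.
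\end{enumerate}

\paragraph{Linear solutions.}
The linear solutions of $f_{\bar z}=H(f_z)$ are
$$A_wz=wz+H(w)\bar z,\qquad w\in\C .$$
None of them is zero. Each difference $A_w-A_{w'}$ is $K$-quasiconformal, with determinant at least $(1-k^2)|w-w'|^2$. For a unit vector $e$, the map
\be\label{eval}
w\mapsto A_we=e\,(w+\bar e^2H(w))
\ee
is a bi-Lipschitz $K$-quasiconformal homeomorphism of $\C$. In particular there is a unique $w_e=w_{-e}$ such that $A_{w_e}e=0$. Let
$$D=\{w:\det A_w<0\}=\{w:|w|<|H(w)|\}.$$
Along each ray from the origin $|w|-|H(w)|$ starts negative and increases at rate at least $1-k$. Hence $D$ is a star-shaped Jordan domain, on which $|w|\le|H(w)|\le|H(0)|/(1-k)$, and $\partial D=\{\det A_w=0\}$ consists of the points $w_e$.

The formula $\bar e^2=-w/H(w)$ shows that $w_e\mapsto\R e$ is a homeomorphism from $\partial D$ to the circle of lines. Since $H$ has no zeros in $\overline D$, the line $\R e$ turns monotonically through the angle $-\pi$ as $w_e$ goes once counterclockwise around $\partial D$.

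Define the nonzero real-linear functional $\ell_e(v)=A_{w_e}(ie)\times v$. It depends continuously on $e$ and vanishes on the range of $A_{w_e}$. From $\det B=Be\times B(ie)$ we get
\be\label{monotone}
\ell_e(A_we)=\det(A_w-A_{w_e})-\det A_w\ge(1-k^2)|w-w_e|^2\qquad\text{for }w\in\overline D .
\ee

\paragraph{Chords.}
In the rest of this section we consider, more generally, maps $f\in W^{1,2}_{\rm loc}(\C)$ with $|f(z)|\le C(1+|z|)$ such that at almost every point
\be\label{inclusion}
Df=0\qquad\text{or}\qquad f_{\bar z}=H(f_z).
\ee
Global solutions are of this kind, since $Df=0$ a.e.\ on $\Lambda$. For $w\notin\overline D$ the map $f-A_wz$ is quasiregular in all of $\C$, because its differential is either $-A_w$ or $A_{f_z}-A_w$. In particular $f$ is continuous.

For $z\neq\zeta$ we define the \emph{chord map} $Q(z,\zeta)\in\C$ by
\be\label{chord}
f(z)-f(\zeta)=A_{Q(z,\zeta)}(z-\zeta).
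\ee
By \eqref{eval} it is well defined and continuous.

\begin{lemma}\label{lem:qr}
The map $Q$ is bounded, and $f$ is Lipschitz. For fixed $\zeta$, the map $Q(\cdot,\zeta)$ is quasiregular
\begin{enumerate}
\item[(i)] on any open subset of $\C\setminus\{\zeta\}$ where $f_{\bar z}=H(f_z)$ a.e.,
\item[(ii)] on $\{z:Q(z,\zeta)\in B\}$, for any open disk $B$ with $\overline B\cap\overline D=\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $|w|-|H(w)|>C$, where $C$ is the growth constant of $f$. On large circles the quasiregular map $f-A_wz$ winds once around any given point, so it is injective. This says that $Q$ omits the value $w$. Hence $Q$ is bounded, and $f$ is Lipschitz by \eqref{chord}.

Write $Q=Q(z,\zeta)$ and $Q'=Q(z',\zeta)$. Subtracting two copies of \eqref{chord} gives
$$(Q'-Q)(z'-\zeta)+(H(Q')-H(Q))\,\overline{(z'-\zeta)}=f(z')-f(z)-A_Q(z'-z).$$
Thus $Q(\cdot,\zeta)$ is locally Lipschitz. Let $z'\to z$ at a point where $f$, $Q$ and $H\circ Q$ are differentiable. Since $|D(H\circ Q)v|\le k|DQ\,v|$ for all $v$, we obtain
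$$(z-\zeta)\,(I+N)\,DQ=Df-A_Q$$
for some real-linear $N$ with $\|N\|\le k$. The factor $I+N$ is invertible and $K$-quasiconformal. The right side is $K$-quasiconformal where $f_{\bar z}=H(f_z)$. Where $Df=0$ it equals $-A_Q$, which is uniformly quasiconformal for $Q\in\overline B$.
\end{proof}

\begin{proposition}\label{prop:range}
If $f$ is not affine then $Q$ takes its values in $\overline D$.
\end{proposition}

\begin{proof}
Fix $\zeta$, and let $X$ be the closure of the range of $Q=Q(\cdot,\zeta)$. Suppose that $X\not\subset\overline D$. Since $X$ is compact and $\C\setminus\overline D$ is connected and unbounded, $X$ has a boundary point outside $\overline D$. Choose $b\notin X$ so near to it that, with $\delta=\operatorname{dist}(b,X)$, the closed disk of radius $2\delta$ about $b$ misses $\overline D$.

By Lemma \ref{lem:qr}(ii) we can factor $Q=\Phi\circ\chi$ on the set $\{|Q-b|<2\delta\}$. The function
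$$\log^+\frac{2\delta}{|Q\circ\chi^{-1}-b|}$$
is continuous on $\C\setminus\{\chi(\zeta)\}$ and harmonic where it is positive. Hence it is subharmonic. Its supremum is $\log2$, and a bounded subharmonic function on a punctured plane is constant. So $|\Phi-b|\equiv\delta$ on the whole punctured plane. Then $Q$ is constant and $f$ is affine.
\end{proof}

In particular a non-affine $f$ has Lipschitz constant at most $2|H(0)|/(1-k)$. Letting $\zeta\to z$ shows that $f_z\in\overline D$ at every point of differentiability where $f_{\bar z}=H(f_z)$.

\begin{corollary}\label{cor:convex}
Every fiber $f^{-1}(c)$ is convex.
\end{corollary}

\begin{proof}
We may assume that $f$ is not affine. Suppose $f(z_1)=f(z_2)$, let $z$ lie strictly between $z_1$ and $z_2$, and put $e=(z_2-z_1)/|z_2-z_1|$. By \eqref{monotone} the numbers $\ell_e(f(z)-f(z_1))$ and $\ell_e(f(z_2)-f(z))$ are nonnegative. Their sum is zero, so both vanish. Then \eqref{monotone} gives $Q(z,z_1)=w_e$, that is, $f(z)=f(z_1)$.
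\end{proof}

\section{The zero set}

From now on $f$ is a global solution, so $\Lambda$ is closed and convex. If $\Lambda$ has no interior points then $f_{\bar z}=H(f_z)$ almost everywhere. In that case $Q(\cdot,\zeta)$ is constant by Lemma \ref{lem:qr}(i) and Liouville's theorem, and $f$ is affine. Thus for a non-affine solution $\Lambda$ has interior points, and $\Lambda\ne\C$.

\paragraph{Compactness.}
In $\Omega$ the difference quotients of $f$ are bounded and $K$-quasiregular, and so are their limits $f_x,f_y$. Therefore $f\in C^1\cap W^{2,2}_{\rm loc}$ there. Since $f_x=f_z+H(f_z)$, it follows from \eqref{eval} that $f_z$ is $K^2$-quasiregular in $\Omega$.

\begin{lemma}\label{lem:compact}
Let $H_j$ be $k$-Lipschitz and converge to $H$ locally uniformly. Let $f_j$ be a non-affine global solution for $H_j$ whose zero set $\Lambda_j$ contains $0$. Along a subsequence, $f_j$ converges locally uniformly to a global solution $f$ for $H$, and $\Lambda_j$ converges locally in the Hausdorff sense to a closed convex set $\Lambda_\infty\subset\Lambda$. Outside $\Lambda_\infty$ the convergence is locally $C^1$. If $\Lambda$ has interior points then $\Lambda=\Lambda_\infty$.
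\end{lemma}

\begin{proof}
The $f_j$ are uniformly Lipschitz, so the limits exist along a subsequence and $f=0$ on $\Lambda_\infty$. Outside $\Lambda_\infty$ the maps $(f_j)_z$ form a normal family. Hence the convergence is $C^1$ there, and $f_{\bar z}=H(f_z)$. In particular $Df\ne0$ outside $\Lambda_\infty$, so $\Lambda\setminus\Lambda_\infty$ has measure zero. As both sets are closed and convex, the last claim follows.
\end{proof}

\paragraph{Strict convexity.}
Let $\Lambda$ be a closed strip or half-plane parallel to $e$, and let $\pi$ be the nearest point projection onto $\Lambda$. Then $A_{w_e}(z-\pi(z))$ is a global solution. We call these solutions \emph{one-dimensional}. A global solution which is neither affine nor one-dimensional is called \emph{curved}.

\begin{proposition}\label{prop:shape}
Let $f$ be curved.
\begin{enumerate}
\item[(i)] $\Lambda$ is strictly convex with $C^1$ boundary. Either it is bounded, or its recession cone is a single ray.
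\item[(ii)] $f$ is injective on $\Omega$, and $f_z(\Omega)\subset D$.
\item[(iii)] $f_z|_\Omega$ extends continuously to $\partial\Lambda$, with value $w_\tau$ at a point where the unit tangent is $\tau$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first show that a non-affine solution is one-dimensional as soon as $\partial\Lambda$ contains a segment. Let $e$ be the direction of the segment, $\zeta$ an endpoint, and $G$ the adjacent component of $\Omega$. Along the segment $Q(\cdot,\zeta)=w_e$, so by (R) we have $f=A_{w_e}(z-\zeta)$ in $G$. Hence $\partial G$ lies in the line $\zeta+\R e$, and since $\Lambda$ has interior points, $G$ is a half-plane. Then $\Lambda$ contains a line, so it is a half-plane or a strip. The same argument applies on the other side of a strip.

Thus for curved $f$ the set $\Lambda$ is strictly convex, and $\Omega$ is connected. The tangent cone of $\Lambda$ at a boundary point is a limit of homothetic copies of $\Lambda$ and has interior points. By Lemma \ref{lem:compact} it is the zero set of a global solution, so by the previous paragraph it is a half-plane. Hence $\partial\Lambda$ is $C^1$. In the same way, if the recession cone had interior points it would contain a half-plane. This is impossible, since $\Lambda$ contains no line. This proves (i).

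The map $f$ is not affine on $\Omega$, since it vanishes on a strictly convex curve. So $f_z$ is an open map on $\Omega$, and $Q(\cdot,\zeta)$ is an open map on $\Omega\setminus\{\zeta\}$ for each $\zeta$. By Proposition \ref{prop:range} their values lie in $D$. There $A_w$ is invertible, and \eqref{chord} gives (ii).

For (iii), let $z_j\in\Omega$ tend to $z_0\in\partial\Lambda$. Let $\zeta_j$ be the point of $\Lambda$ nearest to $z_j$, and $d_j=|z_j-\zeta_j|$. The sets $(\Lambda-\zeta_j)/d_j$ converge to a half-plane parallel to the tangent $\tau$ at $z_0$, and the points $(z_j-\zeta_j)/d_j$ converge to its outer unit normal. By Lemma \ref{lem:compact} the maps $f(\zeta_j+d_jz)/d_j$ converge to the one-dimensional solution, in $C^1$ near that point. Thus $f_z(z_j)\to w_\tau$.
\end{proof}

\paragraph{Bounded zero sets.}
Suppose that $f$ is curved and $\Lambda$ is bounded. Then $f_z$ has a removable singularity at $\infty$. We call $a=f_z(\infty)$ the \emph{slope} of $f$. The map $f_z$ is open on $\Omega\cup\{\infty\}$, with values in $\overline D$ and boundary values in $\partial D$. Therefore
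\be\label{onto}
a\in D\qquad\text{and}\qquad f_z(\Omega\cup\{\infty\})=D .
\ee

We will twice use the following observation. If $h:\C\cup\{\infty\}\to\C$ is continuous, and quasiregular outside a compact convex set $S$ with interior points, then
\be\label{image}
h(\C)=h(S).
\ee
Indeed $h(\partial S)$ has winding number zero around any $c\notin h(S)$. By the argument principle in the exterior of $S$, the value $c$ is not attained there.

\begin{lemma}\label{lem:decay}
The map $g=f-A_az$ has a finite limit at $\infty$, and $g(\C)=-A_a\Lambda$.
\end{lemma}

\begin{proof}
We may assume $0\in\Lambda$. As $f=A_az+o(|z|)$, the nonconstant quasiregular map $Q=Q(\cdot,0)$ tends to $a$ at infinity. So on large circles $Q-a$ has winding number $-m$ for some $m\ge1$. Now
$$g=(Q-a)z+(H(Q)-H(a))\bar z,$$
and the second term is smaller than the first. Thus $g$ has winding number $1-m\le0$ on large circles. On the other hand $g$ is quasiregular in $\Omega$ and has linear growth, so its holomorphic factor has at worst a pole at $\infty$. A pole would give a positive winding number. Hence the singularity is removable, and \eqref{image} gives the second claim.
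\end{proof}

\begin{proposition}\label{prop:uniq1}
Two curved solutions with bounded zero sets and the same slope are homothetic.
\end{proposition}

\begin{proof}
Let $f,\tilde f$ be the two solutions. Replace $\tilde f$ by a homothetic copy for which $\tilde\Lambda$ contains $\Lambda$ and is as small as possible. Then $\Lambda\cap\partial\tilde\Lambda$ contains two distinct points $p_1,p_2$, since otherwise a small translation would move $\Lambda$ into the interior of $\tilde\Lambda$.

The difference $h=f-\tilde f$ is quasiregular in $\tilde\Omega$ and equals $f$ on $\tilde\Lambda$. By Lemma \ref{lem:decay} it has a finite limit at $\infty$. Suppose that $h$ is not constant in $\tilde\Omega$. Then $V=h(\tilde\Omega)\setminus\{0\}$ is open and connected, and \eqref{image} gives $V\subset f(\tilde\Lambda\setminus\Lambda)$. Since $f|_\Omega$ is a homeomorphism onto an open set, $V'=f^{-1}(V)$ is a connected subset of $\tilde\Lambda\setminus\Lambda$. Its closure contains every $p\in\partial\tilde\Lambda\setminus\Lambda$, because $h(z)\to f(p)\ne0$ as $z\to p$ from $\tilde\Omega$.

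The chord $[p_1,p_2]$ lies in $\Lambda$ and cuts the strictly convex set $\tilde\Lambda$ in two. So $V'$ lies on one side of it, and the arc of $\partial\tilde\Lambda$ on the other side is contained in $\Lambda$. On this arc $h=0$, and (R) gives a contradiction.

Therefore $h$ is constant in $\tilde\Omega$, and the constant is $h(p_1)=0$. It follows that $\partial\tilde\Lambda\subset\Lambda$. Hence $\tilde\Lambda=\Lambda$ and $\tilde f=f$.
\end{proof}

Applying this to $f$ and $-f(-z)$ shows that $\Lambda$ is centrally symmetric.

\section{The hodograph plane}

In $\Omega$ we have $df=A\,dz$ with $A=A_{f_z}$, and hence $dA\wedge dz=0$. If we regard the position as a function $Z$ of $w=f_z$, this becomes the \emph{linear} equation $dA\wedge dZ=0$. In any real coordinates $(\xi,\eta)$ on $D$ it reads
\be\label{hodograph}
A_\xi Z_\eta=A_\eta Z_\xi ,
\ee
where $A_\xi,A_\eta$ are the partial derivatives of the matrix $A_w$.

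\paragraph{Unbounded zero sets.}
If $f$ is curved and the recession cone of $\Lambda$ is the ray through the unit vector $e$, we call $e$ the \emph{axis} of $f$. We need the following uniqueness theorem \cite[Section 6.2]{AIM}. If $\mu,\nu$ are measurable on $\C$ and $|\mu|+|\nu|\le k'<1$, then
\be\label{beltrami}
G_{\bar z}=\mu\,G_z+\nu\,\overline{G_z}
\ee
has only one solution which is a $W^{1,2}_{\rm loc}$ homeomorphism of $\C$ fixing $0$ and $1$.

\begin{proposition}\label{prop:uniq2}
If $f$ has axis $e$, then $f_z$ is a homeomorphism from $\overline\Omega\cup\{\infty\}$ onto $\overline D$ which sends $\infty$ to $w_e$. Two curved solutions with the same axis are homothetic.
\end{proposition}

\begin{proof}
Each line direction other than $\R e$ is tangent to $\partial\Lambda$ at exactly one point, and $\R e$ is the limiting direction at both ends. By Proposition \ref{prop:shape}(iii), the boundary values of $f_z$ extend to a homeomorphism of the Jordan curve $\partial\Lambda\cup\{\infty\}$ onto $\partial D$. After a Sto\"ilow factorization and a Riemann map, $f_z$ becomes a bounded holomorphic function on the disk. It is the Poisson integral of its boundary values, so it is continuous on the closed disk. The argument principle now gives the first claim.

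Let $Z$ be the inverse of $f_z$, and write $w=\xi+i\eta$. Quasiconformal maps are differentiable a.e.\ and preserve null sets. So the chain rule applies, and \eqref{hodograph} holds a.e.\ in $D$.

For $z\in\Omega$ and $\zeta\in\Lambda$, \eqref{monotone} gives $\ell_{e'}(f(z))\ge0$, where $e'=(z-\zeta)/|z-\zeta|$. Letting $\zeta\to\infty$ in the direction $e$ we find $\ell_{-e}(f)\ge0$. Write $\ell_{-e}(v)=\Im(cv)$ with $c\in\C\setminus\{0\}$, and put
$$g=c\,(f-A_{w_e}z),\qquad B=c\,(A_w-A_{w_e}).$$
Then $\Im g=\ell_{-e}(f)$ is nonnegative and vanishes on $\partial\Lambda$. The map $G=g\circ Z$ is nonconstant and quasiregular, and $dG=B\,dZ$. By \eqref{hodograph},
\be\label{Geq}
G_\eta=BA_\xi^{-1}A_\eta B^{-1}G_\xi .
\ee
The coefficients here depend only on $H$ and $e$.

At a.e.\ point, \eqref{Geq} defines a two-dimensional space of real-linear maps. Each of them is the composition of $BA_\xi^{-1}$ with the differential of $w\mapsto A_wy$ for a fixed vector $y$, namely $y=B^{-1}G_\xi$. Each is therefore $K^3$-quasiconformal. On such a space the antilinear part is a real-linear function of the complex-linear part, of norm at most $k'=(K^3-1)/(K^3+1)$. In other words \eqref{Geq} has the form \eqref{beltrami}.

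Identify $D$ conformally with the upper half-plane $\H$, with $w_e$ at $\infty$. This preserves the form \eqref{beltrami}. Factor $G=\Phi\circ\chi$, where $\chi$ is a quasiconformal self-map of $\H$ fixing $\infty$. The harmonic function $\Im\Phi$ is nonnegative and vanishes on $\R$, so $\Phi$ is real affine with positive slope. Hence $G$ is a quasiconformal self-map of $\H$ fixing $\infty$. By reflection it extends to a quasiconformal homeomorphism of $\C$, which solves \eqref{beltrami} with the reflected coefficients.

A second solution $\tilde f$ with axis $e$ gives a homeomorphic solution $\tilde G$ of the same equation. Each of $G,\tilde G$ can be made to fix $0$ and $1$ by a real translation and a positive factor. So $d\tilde G=t\,dG$ for some $t>0$. Then $\tilde Z=tZ+c'$ for a constant $c'$, that is, $D\tilde f(tz+c')=Df(z)$. Thus $\tilde f$ is homothetic to $f$.
\end{proof}

\paragraph{Isothermal coordinate.}
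We turn to existence. Assume for the moment that $H$ is smooth. Then $D$ has smooth boundary, and
$$\det(dA)=|dw|^2-|dH|^2$$
is a smooth Riemannian metric on $\overline D$. Given $a\in D$, let $\omega=\xi+i\eta:\overline D\to\overline\D$ be an orientation preserving isothermal diffeomorphism onto the closed unit disk, with $\omega(a)=0$.

Put $T=A_\xi^{-1}A_\eta$. Since $\omega$ is isothermal, $\det(sI+tT)=s^2+t^2$ for real $s,t$, and so $T^2=-I$. Define a real-linear map $L=L_\omega$ by $L(s+it)=s+t\,T(1)$. Then $L(iv)=TL(v)$. Moreover
$$\det L=\frac{A_\xi(1)\times A_\eta(1)}{\det A_\xi}>0,$$
because \eqref{eval} preserves orientation. For every complex function $\lambda$, the vector-valued form $\alpha=L(\lambda\,d\omega)=L(\lambda)\,d\xi+TL(\lambda)\,d\eta$ satisfies
\be\label{wedge}
dA\wedge\alpha=0 .
\ee
To solve \eqref{hodograph} it remains to choose $\lambda$ so that $\alpha$ is closed.

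\begin{rmk}
If $H$ comes from a law $\A$ as in \eqref{minty} below, the metric is $dE\cdot d\A(E)$. When $\A$ is the gradient of an energy density this is its Hessian metric. Then $\omega$ is the intrinsic coordinate of \cite{KP}, and \eqref{hodograph} is the hodograph form of the equation of Amp\`ere used there.
\end{rmk}

\begin{proposition}\label{prop:exist1}
Every $a\in D$ is the slope of a curved solution with bounded zero set.
\end{proposition}

\begin{proof}
Suppose first that $H$ is smooth. We pass to the double cover $\omega=\sigma^2$, so that $w$, $A$ and $L$ become smooth even functions of $\sigma\in\overline\D$. We look for a closed form
$$\alpha=L(m\,\sigma^{-2}d\sigma)$$
with $m$ even and nowhere zero. Multiplying $L^{-1}d\alpha=0$ by $\sigma^2$, we see that closedness is an equation
\be\label{vekua}
m_{\bar\sigma}=p\,m+q\,\bar m .
\ee
Here $p,q$ are bounded. They are odd, being linear in the first derivatives of $L$ with even coefficients.

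As $\sigma=e^{i\theta}$ goes around the unit circle, $w$ goes twice around $\partial D$. So the kernel of $A$ is spanned by a smooth unit vector $\tau(\sigma)$, odd in $\sigma$, which turns strictly monotonically through $-2\pi$. We require $\alpha(\partial_\theta)=L(im/\sigma)$ to be a positive multiple of $\tau$. This says that $m$ is a positive multiple of $n=-i\sigma L^{-1}\tau$. The function $n$ is even. Since $L$ extends over the disk with positive determinant, $n$ has winding number $1-1=0$. Hence $\arg n$ has a smooth even branch.

This Riemann--Hilbert problem of index zero is solved as in \cite{V}. With $m=e^s$ it becomes
$$s_{\bar\sigma}=p+q\,e^{-2i\Im s}\ \text{ in }\D,\qquad \Im s=\arg n\ \text{ on }\partial\D,\qquad \Re s(0)=0 .$$
Insert any even continuous function in place of $s$ on the right side of the first equation. That side is then odd and bounded by $|p|+|q|$. The resulting linear problem has a unique solution, which is even and has a uniform bound in $W^{1,4}(\D)$. Schauder's fixed point theorem gives an even solution $s\in W^{1,4}(\D)\subset C(\overline\D)$.

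The form $\alpha$ is now closed and continuous on $\overline\D\setminus\{0\}$. It changes sign under $\sigma\mapsto-\sigma$, so its period vanishes. Thus $\alpha=dZ$ for a $C^1$ map $Z$ with positive Jacobian. On $\partial\D$ the tangent of the closed curve $Z$ is $\tau$. So this curve is the boundary of a strictly convex compact set $\Lambda$, traversed once clockwise. Near the origin
$$Z=-L_0(m(0)/\sigma)+o(1/|\sigma|),$$
so on small circles $Z$ has winding number $-1$ around any given point. Counting degrees, $Z$ takes each value outside $\Lambda$ exactly once in $\D\setminus\{0\}$, and no value in the interior of $\Lambda$. Being open, it takes no value on $\partial\Lambda$ either. Hence it is a diffeomorphism of $\D\setminus\{0\}$ onto $\C\setminus\Lambda$.

By \eqref{wedge} the form $A\alpha$ is closed. It vanishes along $\partial\D$, since $A\tau=0$. So $A\alpha=dP$ with $P=0$ on $\partial\D$. Put $f=P\circ Z^{-1}$ outside $\Lambda$ and $f=0$ on $\Lambda$. Then $f$ is continuous, and $Df=A\circ Z^{-1}$ outside $\Lambda$. It is therefore a Lipschitz global solution with $f_z(\infty)=a$. Its zero set is convex and differs from $\Lambda$ by a null set, so it equals $\Lambda$.

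For general $H$, let $H_j$ be mollifications of $H$. For large $j$ we have $|a|<|H_j(a)|$, and we obtain solutions $f_j$ of slope $a$. Normalize them so that $\Lambda_j$ contains $0$ and has diameter $1$, and let $f$ be a limit as in Lemma \ref{lem:compact}. The maps $(f_j)_z$ form a normal family on $\{|z|>1\}\cup\{\infty\}$, so $f_z(\infty)=a$. Since $A_a$ is invertible and $f$ vanishes on a set of diameter $1$, the map $f$ is not affine. Thus $\Lambda$ has interior points, and $\Lambda=\Lambda_\infty$ is bounded.
\end{proof}

\begin{proposition}\label{prop:exist2}
Every unit vector $e$ is the axis of a curved solution.
\end{proposition}

\begin{proof}
Take $a_j\in D\setminus\{0\}$ with $a_j\to w_e$, and let $f_j$ have slope $a_j$. By \eqref{onto} there is a point $z_j\in\Omega_j$ where $(f_j)_z=0$. After a homothety, the point of $\Lambda_j$ nearest to $z_j$ is $0$, and $|z_j|=1$. Pass to a limit $f$ as in Lemma \ref{lem:compact}, with $z_j\to z_*\notin\Lambda_\infty$. Then $Df(z_*)=A_0$, which is invertible.

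Suppose $\Lambda_\infty$ were bounded. Then the $\Lambda_j$ would be uniformly bounded for large $j$, and $f_z$ would be a quasiregular map from $(\C\setminus\Lambda_\infty)\cup\{\infty\}$ to $\overline D$ taking the values $0$ and $w_e\in\partial D$. This contradicts the open mapping theorem. So $\Lambda_\infty$ is unbounded. As $Df(z_*)$ is invertible, $f$ is then neither affine nor one-dimensional. Let $e'$ be its axis.

By Lemma \ref{lem:decay} the range of $f_j-A_{a_j}z$ is the convex set $-A_{a_j}\Lambda_j$, which has $0$ on its boundary. Hence the range of $f-A_{w_e}z$ lies in a closed half-plane. On the other hand, Proposition \ref{prop:uniq2} gives
$$f-A_{w_e}z=(A_{w_{e'}}-A_{w_e})z+o(|z|)$$
along each ray with direction different from $e'$. So $A_{w_{e'}}-A_{w_e}$ is not invertible, which means that $e'=\pm e$. One of $f(z)$ and $-f(-z)$ has axis $e$.
\end{proof}

\section{Classification}

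Propositions \ref{prop:shape}, \ref{prop:uniq1}, \ref{prop:uniq2}, \ref{prop:exist1} and \ref{prop:exist2} together give the following.

\begin{theorem}\label{main}
Let $H:\C\to\C$ be $k$-Lipschitz with $k<1$ and $H(0)\ne0$. Up to homothety, the non-affine global solutions of \eqref{fb} are:
\begin{enumerate}
\item[(i)] the one-dimensional solutions, whose zero set is a strip or a half-plane;
\item[(ii)] for each $a$ with $|a|<|H(a)|$, exactly one solution with bounded zero set and $f_z(\infty)=a$;
\item[(iii)] for each unit vector $e$, exactly one solution whose zero set has recession cone $[0,\infty)\,e$.
\end{enumerate}
In (ii) and (iii) the zero set is strictly convex with $C^1$ boundary. In (ii) it is centrally symmetric.
\end{theorem}

\paragraph{Eshelby inclusions.}
Given $\A,E_0,J_0$, define $H$ by
\be\label{minty}
2\bar w=(E-E_0)+(\A(E)-J_0),\qquad 2H(w)=(E-E_0)-(\A(E)-J_0).
\ee
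By \eqref{law} the map $E\mapsto w$ is a homeomorphism of the plane. For increments $\delta E$ and $\delta J$ of $E$ and $\A(E)$ we have $|\delta E-\delta J|^2=|\delta E+\delta J|^2-4\,\delta E\cdot\delta J$. So $H$ is $k$-Lipschitz with $k^2=1-4c/(1+C)^2$. The condition $J_0\ne\A(E_0)$ says that $H(0)\ne0$. Finally
$$|w|^2-|H(w)|^2=(E-E_0)\cdot(\A(E)-J_0),$$
so $D$ corresponds to the set of fields satisfying \eqref{admissible}.

\begin{theorem}\label{thm:eshelby}
Let $\A$ satisfy \eqref{law} and let $J_0\ne\A(E_0)$. Up to a null set, every Eshelby inclusion $U$ is a disjoint union of closed convex sets. The connected ones are as follows.
\begin{enumerate}
\item[(i)] If $U$ is bounded then $\nabla u$ has a limit $E_\infty$ at infinity, and \eqref{admissible} holds. Every $E_\infty$ satisfying \eqref{admissible} occurs, and determines $\overline U$ up to translation and dilation. This set is strictly convex and centrally symmetric, with $C^1$ boundary.
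\item[(ii)] If $U$ is unbounded then $\overline U$ is a half-plane, a strip, or a strictly convex set with $C^1$ boundary whose recession cone is a ray. Every ray occurs, and determines $\overline U$ up to translation and dilation.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $J$ be the divergence-free current in \eqref{eshelby}, and choose $v$ with $\nabla v=i(J-J_0)$. The map $f=u-E_0\cdot z+iv$ is Lipschitz, and
$$2\overline{f_z}=(\nabla u-E_0)+(J-J_0),\qquad 2f_{\bar z}=(\nabla u-E_0)-(J-J_0).$$
So $Df=0$ in $U$, and $f_{\bar z}=H(f_z)$ a.e.\ outside $U$. In particular $f$ is not affine.

Each of the countably many components of $U$ lies in a fiber of $f$. These fibers are convex by Corollary \ref{cor:convex}. They lie in $U$ up to a null set, since $Df\ne0$ a.e.\ outside $U$. This proves the first claim. If $U$ is connected, we subtract a constant so that $f=0$ on $U$. Then $f$ is a global solution with $\Lambda=\overline U$.

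Conversely, a non-affine global solution $f$ gives a solution of \eqref{eshelby}. We take $U$ to be the interior of $\Lambda$ and $u=E_0\cdot z+\Re f$; the current is $J_0-i\nabla\Im f$. Now apply Theorem \ref{main}.
\end{proof}

\paragraph{Fully nonlinear operators.}
Let $F$ be a function on symmetric $2\times2$ matrices with $F(0)=0$. Assume that it is uniformly elliptic: for some $0<\lambda_0\le\lambda_1$,
$$\lambda_0\tr P\le F(M+P)-F(M)\le\lambda_1\tr P\qquad\text{whenever }P\ge0 .$$

\begin{theorem}\label{thm:obstacle}
Let $u\in W^{2,2}_{\rm loc}(\R^2)$ satisfy $F(D^2u)=1_{\{u\ne0\}}$ a.e.\ and $|u(z)|\le C(1+|z|^2)$. If $u$ is not a polynomial of degree at most two, then it is nonnegative and convex. Up to the rescalings $t^2u((z-c)/t)$ with $t>0$, these remaining solutions are:
\begin{enumerate}
\item[(i)] for each strip or half-plane, one multiple of the squared distance to it;
\item[(ii)] for each positive definite $M$ with $F(M)=1$, exactly one solution with bounded contact set and $D^2u\to M$ at infinity;
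\item[(iii)] for each ray, exactly one solution whose contact set has this ray as its recession cone.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $f=u_x-iu_y$. Then $f_{\bar z}=\frac12\Delta u$ is real, and the eigenvalues of $D^2u$ are $f_{\bar z}\pm|f_z|$. Use $(f_z,f_{\bar z})\in\C\times\R$ as coordinates on symmetric matrices. A nonzero difference of two matrices in $\{F=1\}$ has eigenvalues of opposite signs, whose absolute values have ratio at most $\lambda_1/\lambda_0$. So $\{F=1\}$ is the graph of a real function $H$ on $\C$, with Lipschitz constant at most $(\lambda_1-\lambda_0)/(\lambda_1+\lambda_0)$ and $H(0)>0$. Since $H>0$ on $\overline D$, the domain $D$ corresponds to the positive definite matrices in $\{F=1\}$.

We have $\nabla u=0$ a.e.\ on $\{u=0\}$, so $f$ satisfies \eqref{fb}. Also $u$ solves a linear uniformly elliptic equation with bounded right side. The interior gradient estimate for such equations in two variables \cite[Chapter 12]{GT} shows that $f$ has linear growth. Hence $f$ is a global solution. If it is not affine, then $D^2u\ge0$ a.e.\ by Proposition \ref{prop:range}. The equation forces $u=0$ in the interior of $\Lambda$, and so $u\ge0$ with $\{u=0\}=\Lambda$.

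Conversely, if $f$ is a non-affine global solution for this $H$, then $f_{\bar z}$ is real. So $\bar f$ is the gradient of a function $u$, which is convex and which we normalize to vanish on $\Lambda$. The list now follows from Theorem \ref{main}.
\end{proof}

\begin{rmk}
When $u\ge0$ the growth assumption is automatic, by Harnack's inequality.
\end{rmk}

\section{Examples}\label{se:examples}

\paragraph{The linear case.}
Let $H\equiv1$. Then $D=\D$, the map $L$ is the identity, and $\omega=(w-a)/(1-\bar aw)$. The construction in Proposition \ref{prop:exist1} gives, up to a real factor,
$$m=-(1+\bar a\sigma^2),\qquad Z=\frac1\sigma-\bar a\sigma .$$
This is the Joukowski map onto the exterior of an ellipse. The solution with axis $e=1$ is
$$f=\bar z-(\sqrt z-2i)^2\qquad\text{on }\{\Im\sqrt z>1\},$$
and its zero set is bounded by the parabola $x=y^2/4-1$.

\paragraph{Other shapes.}
Every small centrally symmetric perturbation of the disk is the zero set of a solution for some real $H$. Indeed, let $u$ vanish on $\overline\D$ and satisfy $u_x-iu_y=\bar z-1/z$ outside, so that $w=z^{-2}$. Let $\Psi$ be an odd diffeomorphism of $\C$ which is the identity outside $\{|z|\le2\}$ and is $C^3$-close to the identity. Put $\tilde u=u\circ\Psi^{-1}$ and $\tilde f=\tilde u_x-i\tilde u_y$. On $\{|z|\ge1\}$ we have
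$$\tilde f_z\circ\Psi=w+\varepsilon_1,\qquad \tilde f_{\bar z}\circ\Psi=1+\varepsilon_2,$$
where $\varepsilon_1,\varepsilon_2$ are even, $C^1$-small, and zero for $|z|\ge2$. They are therefore functions of $w\in\overline\D$ with small Lipschitz constants.

The formula $H(w+\varepsilon_1)=1+\varepsilon_2$ now defines a real function with small Lipschitz constant and $H(0)=1$, which we extend to $\C$. Then $\tilde f$ is a global solution with zero set $\Psi(\overline\D)$. Reading \eqref{minty} backwards, we get a law $\A$ satisfying \eqref{law} for which $\Psi(\D)$ is an Eshelby inclusion.

\paragraph{Power laws.}
Let $\A(E)=|E|^{p-2}E$ with $1<p<\infty$. For $p\ne2$ this law violates \eqref{law} at $0$ and at $\infty$. The result persists when the inclusion dissipates energy, that is, when $E_0\cdot J_0>0$. This excludes voids and perfect conductors, which we do not treat for these laws.

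\begin{corollary}
Theorem \ref{thm:eshelby} holds for $\A(E)=|E|^{p-2}E$, provided that $J_0\ne\A(E_0)$ and $E_0\cdot J_0>0$.
\end{corollary}

\begin{proof}
Formula \eqref{minty} still defines a $1$-Lipschitz function $H$ on $\C$. Let $w_0$ correspond to $E=0$. The inequalities \eqref{law} hold with $c$ and $C$ comparable to $(|E|+|E'|)^{p-2}$. So for compact sets $S\not\ni w_0$ and $S'$ there is $k<1$ with
\be\label{local}
|H(w)-H(w')|\le k|w-w'|\qquad\text{for }w\in S,\ w'\in S'.
\ee
The map \eqref{eval} is still a homeomorphism. Indeed it records the component of $E$ along $e$ and the component of $\A(E)$ along $ie$, and for fixed $E\cdot e$ the latter is an increasing bijective function of $E\cdot ie$. Hence $\{\det A_w=0\}$ is again a Jordan curve. The set $D$ is nonempty and bounded, so it is the interior of this curve. The assumption $E_0\cdot J_0>0$ says that $w_0\notin\overline D$.

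Let $f$ come from an Eshelby inclusion. It is Lipschitz and not affine, so $Q(\cdot,\zeta)$ is continuous, bounded and nonconstant. By \eqref{local}, the proof of Lemma \ref{lem:qr}(ii) applies to disks whose closure misses $\overline D\cup\{w_0\}$. This set has connected complement, so the proof of Proposition \ref{prop:range} shows that it contains the range of $Q(\cdot,\zeta)$. The range is connected and is not a point, so it lies in $\overline D$. Therefore $f_z\in\overline D$ a.e.\ outside $U$.

By \eqref{local} and Kirszbraun's theorem, $H|_{\overline D}$ extends to a strict contraction $\tilde H$ of $\C$. The Jordan curve $\{|w|=|\tilde H(w)|\}$ contains $\partial D$, so $\tilde H$ has the same domain $D$. For both $H$ and $\tilde H$, a non-affine Lipschitz solution of \eqref{inclusion} uses only values $f_z\in\overline D$, where the two functions agree. The two problems thus have the same non-affine solutions, and the proof of Theorem \ref{thm:eshelby} applies.
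\end{proof}

\end{document}
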